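# Every fibered link in the 3-sphere is real algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Benedetti–Shiota conjecture: every fibered link in $S^3$ is the link of an isolated critical point of a polynomial map $f:\mathbb R^4\to\mathbb R^2$. Moreover, $f$ can be chosen so that $f/|f|$ is the fibration on all small spheres.

## 1. Introduction

Let $f:(\mathbb R^4,0)\to(\mathbb R^2,0)$ be a polynomial map with an isolated critical point. Its link $f^{-1}(0)\cap S^3_\varepsilon$ is called *real algebraic*. Milnor [M] proved that such links are fibered. He also pointed out two weaknesses of this theorem: examples are hard to find, and the fibration need not be $f/|f|$.

The second weakness is the subject of the theory of *$d$-regularity* of Cisneros-Molina, Menegon, Seade and Snoussi [CSS, CMSS]. Here $f$ is $d$-regular exactly when $f/|f|$ is a submersion on all small spheres, away from the link. The first weakness led Benedetti and Shiota [BS] to conjecture that every fibered link is real algebraic.

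Besides links of complex plane curves, the known cases include:

* fibered links with an antipodally odd fibration, in particular $K\#K$ for every fibered knot $K$ (Looijenga [L]);
* the figure-eight knot (Perron [Pe], Rudolph [R]);
* fibered links of germs $f\bar g$ (Pichon [Pi]);
* closures of T-homogeneous braids, and of products of the dual Garside element with a positive Birman–Ko–Lee word (Bode [B]).

To my knowledge, [B] is the strongest previous result. Akbulut and King [AK] realized all links, but allowing critical points outside $f^{-1}(0)$.

**Theorem.** *For every open book $(K,\theta)$ of $S^3$ there is a polynomial map $f:(\mathbb R^4,0)\to(\mathbb R^2,0)$ with an isolated critical point at $0$ such that, for all small $\varepsilon>0$, the pair $(f^{-1}(0)\cap S^3_\varepsilon,\ f/|f|)$ is an open book isotopic, after rescaling, to $(K,\theta)$.*

**Corollary.** *A link in $S^3$ is real algebraic if and only if it is fibered. Every such link is realized by a $d$-regular polynomial.*

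**Plan.** Looijenga's idea is that a map $S^3\to\mathbb C$ which is even or odd under the antipodal map can be approximated by a homogeneous polynomial. Section 3 shows, using two further blow-ups, that a piecewise symmetry is enough. Sections 4 and 5 construct an obstruction to piecewise symmetry, with values in an abelian cut-and-paste group. Section 6 shows that a Hopf plumbing changes this obstruction by a universal constant, and that the constants can be made to cancel.

We use standard differential topology, including the disc theorem and the theorems of Alexander and Cerf on $S^3$. We also use two further results.

**(GG)** (Giroux–Goodman [GG, Theorem 1 and §1].) Every open book of $S^3$ is obtained from the trivial one by Hopf plumbings, their inverses, and isotopies.

Plumbing is local in the following sense. Put $P(y)=1-y_1^2-y_2^2+2iy_2$. Every open book has oriented charts $\mathbb R^3$ in which its fibration is $\arg P$. Up to isotopy, a positive plumbing replaces $P$, in such a chart, by a fixed map $P'$ equal to $P$ outside a compact set. Negative plumbing is the mirror image.

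**(BK)** (Bochnak–Kucharz [BK, Theorem 1.1]; see also [BW, Theorem 6.8].) Let $C$ be a compact smooth curve in a compact nonsingular real algebraic threefold. If its mod 2 homology class is algebraic, then $C$ is $C^\infty$-approximable by nonsingular algebraic curves.

## 2. Book maps

All maps are smooth and all 3-manifolds are oriented. "Near $C$" means on a neighbourhood of $C$.

A *book map* on a 3-manifold is a complex function $g$ that is a submersion at its zeros and whose argument is a submersion elsewhere. This condition is $C^1$-open on compact sets. Open books of $S^3$ correspond to book maps up to positive factors.

An *equivalence* replaces $g$ by $\lambda\cdot(g\circ\psi)$, where $\lambda>0$ and $\psi$ is an orientation-preserving diffeomorphism. It is *supported in* an open set $O$ if $\lambda=1$ and $\psi=\mathrm{id}$ outside a compact subset of $O$. Equivalence classes on $S^3$ are isotopy classes of open books.

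**Stability.** If a path of book maps is constant outside a compact subset of $O$, its endpoints are related by an equivalence supported in $O$. Indeed, the equation $\dot g+dg(X)=\mu g$, with $\mu$ real, is locally solvable. Patch the solutions by a partition of unity and integrate $X$. In particular, $-g$ is equivalent to $g$ on $S^3$.

Write $(z,x)$ for the coordinates on $\mathbb C\times\mathbb R$. A book map on $S^3\subset\mathbb C^2$ is *trivial* if it is equivalent to the first coordinate. Under stereographic projection from a zero, that coordinate becomes a positive multiple of $z$.

A compact set is *small* for $g$ if a neighbourhood of it has an embedding $\Phi$ into $\mathbb C\times\mathbb R$ with $z\circ\Phi=\lambda g$, $\lambda>0$. By the disc theorem, the germ of $g$ along a small closed ball extends to a trivial book map on $S^3$.

**Lemma 2.1.** *Let $g$ have a zero in a connected open set $O$. Let $Q\subset O$ be a closed ball that is small for a book map $g'$ defined near $Q$. Then an equivalence supported in $O$ makes $g=g'$ near $Q$.*

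*Proof.* Near the zero, take coordinates in which $g=z$. Compose the embedding for $g'$ with a homothety, and if necessary with $x\mapsto-x$, so that it maps into this chart and preserves orientation. By the disc theorem, its germ along $Q$ extends to a diffeomorphism supported in $O$. ∎

**Lemma 2.2.** *Let $\gamma$ be an arc on which $g\ne0$ and $\theta=\arg g$ is a Morse function. Any embedding of $\gamma$ in $\mathbb C\times\mathbb R$ of the form $(re^{i\theta},x)$, $r>0$, extends to an orientation-preserving embedding $\Phi$ of a neighbourhood with $z\circ\Phi=\lambda g$. One may prescribe such an extension near the endpoints, and change its framing by any integer.*

*Proof.* We must extend $r$ and $x$ so that $(dr,dx)$ is an isomorphism of the correct orientation on $\ker d\theta$. This is possible near each critical point of $\theta|_\gamma$, because $(r',x')\ne0$ there. Elsewhere $\ker d\theta$ is transverse to $\gamma$, so the choice amounts to an arbitrary path in $GL_2^+(\mathbb R)$. This group is connected, and its loops change the framing. ∎

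A *round chart* for $g$ is a small closed ball $E$, with an embedding $\Phi$ for which $\Phi(E)$ is a round ball. Every point lies in the interior of a round chart.

A *finger* is an arc that meets the zero set only at one endpoint. The other endpoint is its *tip*. A finger is *generic* for $E$ if it is not tangent to the zero set, it is transverse to $\partial E$ with endpoints off $\partial E$, and $\arg g$ is Morse on it.

**Lemma 2.3.** *The union of a round chart $E$ and finitely many disjoint generic fingers is small.*

*Proof.* Take $\Phi$ orientation-preserving. Near each endpoint outside $E$ that is a zero, define $\Phi$ by an oriented chart $(g,x)$. Translate these charts in $x$ so that their images avoid $\Phi(E)$ and each other.

There remain finitely many arcs without zeros. We must choose their images $(re^{i\theta},x)$, with $\theta$ prescribed. The complement of $\Phi(E)$ in each open half-plane $\arg z=\text{const}$ is connected. So from each prescribed end we can reach large $r$ while avoiding $\Phi(E)$, during a parameter interval so short that $\theta$ hardly changes. Keep $r$ large in between.

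Since $\theta$ is Morse, the pairs of parameters with equal $\theta$ form a set of dimension at most one. A generic choice of the two functions $r,x$ therefore makes the curves embedded and disjoint. Apply Lemma 2.2. ∎

A *pair* is an ordered pair $\mathbf g=(g_0,g_1)$ of book maps on the same manifold. It is *diagonal* on a set if $g_0=g_1$ near that set. Put
$$\mathbf g^*=(-g_1,-g_0).$$
An equivalence of pairs changes the two members independently. It is *common* if it changes them in the same way. A pair on $S^3$ is *trivial* if both members are. A set is small for a pair if it is small for both members.

**Lemma 2.4.** *Let $p,q$ be interior points of an arc $\gamma$. Suppose a pair is diagonal on $\gamma\setminus(p,q)$ and vanishes at $p$ and $q$. Then an equivalence supported in any given neighbourhood of $[p,q]$ makes it diagonal on $\gamma$, with zeros at $p$ and $q$.*

*Proof.* Take tubular coordinates $(z,x)$ with $\gamma=\{z=0\}$. By Lemma 2.1, a common equivalence makes $g_0=g_1=z$ near $p$ and $q$. Choose $m\in(p,q)$. Reparametrizing $x$ near the axis, separately for the two members, we arrange that $g_0=z$ near $[m,q]$ and $g_1=z$ near $[p,m]$.

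It now suffices to treat a segment $I$ such that one member equals $z$ near $I$, and the other member $g$ equals $z$ near $\partial I$. Perturb $I$, fixing it near its ends, to a graph $I'$ over the axis. Do this so that, outside two end portions on which $g=z$, the map $g$ has no zeros on $I'$ and its argument is Morse.

Lemma 2.2 gives an embedding $\Phi$ near $I'$ with $z\circ\Phi=\lambda g$. We take it to be the identity near the end portions, and along $I'$ to preserve $x$ and have $r$ small. Then $\Phi(I')$ is again a graph over $I$, so it is isotopic to $I$ in a thin tube.

Let $\varphi$ be a diffeomorphism supported near the interior of $I$ that carries $I$ to $I'$. For the appropriate framing, the germ $\Phi\circ\varphi$ extends to a diffeomorphism $\psi$, also supported near the interior of $I$. Near $I$, the maps $z\circ\psi$ and $g\circ\varphi$ agree up to a positive factor. ∎

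## 3. Piecewise symmetric books are algebraic

Let $a$ be the antipodal map of $S^3$, and fix a sign $s=\pm1$. To a book map $G$ on $S^3$ we attach the pair
$$\mathbf g=(G,\ s\,G\circ a).$$
It satisfies $\mathbf g\circ a=(sg_1,sg_0)$. If $O\cap aO=\emptyset$, an equivalence of this pair supported in $O$ amounts to an equivalence of $G$ supported in $O\cup aO$. All local operations on the attached pair are understood in this way.

A *tube* for a pair is a cylinder $\{|\zeta|\le1,\ x_1\le x\le x_2\}$, in coordinates $(\zeta,x)\in\mathbb C\times\mathbb R$, near which
$$\mathbf g(-\zeta,x)=\mathbf g^*(\zeta,x).\tag{1}$$

A *configuration* for a pair on $S^3$ consists of finitely many disjoint closed balls, and disjoint tubes attached to them as 1-handles. The pair must be diagonal on the closure of the complement of their union. Near each end disc, the boundary of the ball must be a level set of $x$. In a configuration *for $G$*, we also require that $a$ permute the balls and tubes freely, respecting coordinates.

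We call $G$ *piecewise symmetric* if it has a configuration in which every ball has coordinates $\{|y|\le1\}\subset\mathbb R^3$ with two properties. First, near the ball,
$$\mathbf g(-y)=\mathbf g^*(y).\tag{2}$$
Second, $y\mapsto-y$ permutes the end discs, and near them has the form $(\zeta,x)\mapsto(\zeta,\pm x+\text{const})$.

**Proposition 3.1.** *The Theorem holds for the open book of a piecewise symmetric map $G$.*

*Proof.* **Step 1: normalization.** Consider the spheres $|y|=1$, the annuli $|\zeta|=1$, and the circles where they meet. Near the orbit of any of their points, diagonality and the identities (1), (2), as far as they apply there, say that $G$ is equivariant up to signs under a free local action of $(\mathbb Z/2)^k$. So any small perturbation near such a point can be symmetrized. By transversality we may assume:

* the zero set is transverse to the spheres and annuli, and misses the circles;
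* $\arg G$ is Morse on the spheres, annuli and circles;
* its critical points on the spheres and annuli do not lie on the circles.

Using equivariant collars and reparametrizing radii, extend the coordinates to $|y|<3$ and $|\zeta|<3$, so that the tubes are radial in each ball chart. Prolong them radially to the centres, which we exclude. We call the results *long tubes*. In a ball chart, $\zeta$ is an even function of $y/|y|$, and we may take $x=\pm|y|+\text{const}$.

**Step 2: three blow-ups.** Let $X_0=(S^3\times\mathbb R)/\pm1\to\mathbb R^4$, $(q,t)\mapsto tq$, be the blow-up of the origin. Let $X_1\to X_0$ blow up the points of the exceptional $\mathbb{RP}^3$ given by the centres of the balls. Let $M\subset X_1$ be the strict transform of $\mathbb{RP}^3$.

The axes of the long tubes enter each centre in opposite pairs. They therefore close up to a compact smooth curve $C\subset M$, transverse to the new exceptional divisor. Let $X\to X_1$ be the blow-up of $C$. Write $D_0,D_1,D_2$ for the total transforms of the three exceptional divisors, $t,u,w$ for local equations of them, and $E$ for their union.

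Choose a function $A(r)$ equal to $1+r^2$ near $0$ and to $r$ for $r\ge2$, with $A'>0$ for $r>0$. Choose a nonincreasing $\chi(r)$ equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. For $0<v\le\frac12$, define a radial diffeomorphism of Euclidean space by
$$J_v(y)=\frac{A(|y|)\,y}{\sqrt{|y|^2+v^2\chi(|y|)}}.$$
It is the identity for $|y|\ge2$. Interpolate convexly in $v$ so that $J_v=\mathrm{id}$ for $v\ge1$.

On the long tubes, choose a positive $a$-invariant function $\nu(x)$ equal to $|y|$ near the centres. For small $t>0$, let $\pi^1_t$ be $J_t$ in each ball chart, and let $\pi^2_t$ be $(\zeta,x)\mapsto(J_{t/\nu(x)}\zeta,x)$ in each long tube. Both extend by the identity to diffeomorphisms of $S^3$ commuting with $a$. On $X\setminus E=S^3\times(0,\infty)$, near $E$, put
$$H(q,t)=G(\pi^1_t\pi^2_t\,q).$$

We compute $H$ near $E$. Write $s=(-1)^m$, and let $[t]$ be $0$ for $t>0$ and $1$ for $t<0$. In a chart $(q,t)$ of $X_0$, the half $t<0$ represents the points $(aq,|t|)$. Hence
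$$H=\operatorname{sgn}(t)^m\,g_{[t]}\circ\pi^1_{|t|}\circ\pi^2_{|t|}.$$

Over a centre, $X_1$ has charts $y=tY$ and $(y,t)=(u\omega,uv)$ with $|\omega|=1$. Put $R(u,v)=(1+u^2)/\sqrt{1+v^2}$. By (2), the function $g_{[t]}(J_{|t|}y)$ is given in these charts by
$$\operatorname{sgn}(t)\,g_0\Big(\frac{(1+|y|^2)Y}{\sqrt{1+|Y|^2}}\Big)\qquad\text{and}\qquad\operatorname{sgn}(u)\,g_{[v]}\big(R(u,v)\,\omega\big).$$
So, apart from the sign factors, the only possible discontinuity of $g_{[t]}\circ\pi^1$ is the jump from $g_0$ to $g_1$ across $M$. The map $\pi^2$ extends to a local diffeomorphism on $X_1\setminus C$ that preserves the divisors and carries $M\setminus C$ off the region $|\zeta|\le1$. By diagonality, $H$ has no such jump along $M\setminus C$.

Near $C$ we use the equation $v$ of $M$, which is $t/\nu$ away from the centres. There $H$ is, up to the signs already found, $g_{[v]}(J_{|v|}\zeta,\tilde x)$. The function $\tilde x$ is smooth. It equals $R(u,v)$ near $D_1$, up to sign and a constant, and elsewhere it restricts to a coordinate on $C$. Now repeat the calculation using (1). In the charts $\zeta=vZ$ and $(\zeta,v)=(w\omega',wv')$ of $X$ we get
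$$\operatorname{sgn}(v)\,g_0\Big(\frac{(1+|\zeta|^2)Z}{\sqrt{1+|Z|^2}},\tilde x\Big)\qquad\text{and}\qquad\operatorname{sgn}(w)\,g_0\big(R(w,v')\,\omega',\tilde x\big).$$
The last formula uses diagonality on $|\zeta|=1$.

Call a function *twisted* if it is locally $\operatorname{sgn}(t^muw)$ times a smooth function. Its jets and $C^k$ norms are those of the smooth factor. We have shown that $H$ is twisted. More precisely, each point of $E$ has centred coordinates $(u_1,\dots,u_k,p)$, with $p\in\mathbb R^{4-k}$ and $E=\{u_1\cdots u_k=0\}$, in which the smooth factor is $\varphi(p,\xi)$. Here $\varphi$ is $\pm G$ in local coordinates, $\xi$ is absent for $k=1$, and
$$\xi=R(u_1,u_2)\quad(k=2),\qquad\xi=\big(R(u_1,u_2u_3),\,R(u_2,u_3)\big)\quad(k=3).\tag{3}$$
For $k=2$, the variable $p$ parametrizes one of the spheres or annuli. For $k=3$ it parametrizes a circle, and $\xi_1=1$, $\xi_2=1$ are the two surfaces through that circle.

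**Step 3: perturbing $H$.** Let $\Sigma\subset E$ be the set of points where $\varphi\neq0$ and $\partial_p\arg\varphi=0$. It is finite by Step 1. Call a positive function $\Lambda$ on $X\setminus E$ *monomial* if locally $\Lambda=e^h\prod|u_i|^{m_i}$, with $h$ smooth and all $m_i>0$.

*Claim. Let $H'$ be twisted, $C^3$-close to $H$ near $E$, and have the same 2-jets on $\Sigma$. Then, near $E$, it restricts to a book map on every level set of a monomial function $\Lambda$. The statement is local. The closeness and the neighbourhood can be chosen uniformly when $h$ is $C^1$-bounded and the $m_i$ lie in a compact subset of $(0,\infty)$.*

The level sets of $\Lambda$ have tangent fields
$$\partial_{p_j}-\frac{\partial_{p_j}h}{m_1+u_1\partial_{u_1}h}\,u_1\partial_{u_1},$$
which tend to $\partial_{p_j}$ as $u_1\to0$. At a point of $E\setminus\Sigma$, either $\varphi=0$ and $\partial_p\varphi$ has rank two, or $\partial_p\arg\varphi\ne0$. This proves the Claim near such a point. In the first case $H'$ is even a submersion on the level sets.

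At a point of $\Sigma$ we have $k\ge2$. By Step 1, the Hessian $T=\partial_p^2\arg\varphi$ is invertible and the numbers $b_j=\partial_{\xi_j}\arg\varphi$ are nonzero. Put $\theta'=\arg H'$ and $\delta=|p|+\sum u_i^2$. By (3) and the condition on jets, we have uniformly
$$\partial_p\theta'=Tp+O\Big(|p|^2+\sum u_i^2\Big),\qquad u_i\partial_{u_i}\theta'=c_iu_i^2+o(\delta).$$
Here $(c_i)$ is $(2b_1,-b_1)$ or $(2b_1,2b_2,-b_2)$. So the $c_i$ are nonzero and take both signs.

Suppose $d\theta'=c\,d\log\Lambda$ at a nearby point off $E$. Then $c_iu_i^2+o(\delta)=c\,(m_i+o(1))$ for every $i$. Since both signs occur, $c=o(\delta)$. Hence $\sum u_i^2=o(\delta)$, and then $Tp=o(\delta)$. This gives $\delta=o(\delta)$, a contradiction. The Claim follows by compactness of $E$.

**Step 4: the polynomial.** The threefold $M$ is $\mathbb{RP}^3$ blown up at points. Its group $H_1(M;\mathbb Z/2)$ is generated by a general line and by lines in the exceptional planes. By (BK) and transversality, a small isotopy of $X_1$ preserving the divisors carries $C$ to a nonsingular algebraic curve.

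The resulting diffeomorphism lifts to the blow-ups. It identifies $X$ with the real locus of an iterated algebraic blow-up of $\mathbb A^4$ over the origin. Both the old function $|t|$ and the Euclidean norm of this new $\mathbb R^4$ are monomial.

The divisor $-k_0D_0-k_1D_1-D_2$ is very ample over $\mathbb A^4$ for $k_0\gg k_1\gg0$. Take $k_1$ odd and $k_0\equiv m\pmod 2$. Its sections are polynomials, since they are regular on $\mathbb A^4\setminus0$. We thus obtain polynomials $h_1,\dots,h_r$ that are locally $t^{k_0}u^{k_1}w$ times smooth functions without a common zero. Moreover, with $Q=\sum h_j^2$, the coordinates of $\mathbb R^4$ and the functions $h_ih_j/Q$ define an embedding $e$ of $X$ in a Euclidean space.

The function $Q$ is monomial, and each $h_j/\sqrt Q$ is twisted. Therefore
$$H=\sum_j\phi_j\,\frac{h_j}{\sqrt Q},\qquad\text{where }\phi_j=H\,\frac{h_j}{\sqrt Q}\text{ is smooth near }E.$$
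Approximate each $\phi_j$ in $C^3$ by $P_j\circ e$, where $P_j$ is a complex-valued polynomial, keeping the 2-jets on the finite set $\Sigma$. This gives $H'$ as in the Claim. For large $n$,
$$f=Q^{n+1/2}H'=Q^n\sum_j(P_j\circ e)\,h_j$$
is a polynomial with $f(0)=0$ and $df(0)=0$.

Near a point of $E$ where $\varphi=0$, the map $f$ is a submersion on the level sets of $Q$. Near the other points of $E$, the function
$$|f|^{1/(n+1/2)}=Q\,|H'|^{1/(n+1/2)}$$
is monomial, with bounds independent of $n$. Its level sets are regular, and by the Claim $\arg f$ is a submersion on them. So $0$ is an isolated critical point of $f$.

Finally, $H$ on $\{|t|=\varepsilon\}$ is equivalent to $G$. Deform $H$ linearly to $H'$. Then deform $|t|$ to the Euclidean norm through weighted geometric means. By the Claim and stability, $f|_{S^3_\varepsilon}$ is a book map equivalent to $G$ for all small $\varepsilon$. ∎

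## 4. Two cut-and-paste groups

### Connected sums

Take a diagonal zero $p$ of a pair and a diagonal zero $q$ of a trivial pair. At each of them choose oriented coordinates in which both members equal $z$. Glue by
$$(z,x)\mapsto\epsilon\,(z,-x)/(|z|^2+x^2),$$
which preserves orientation and $\arg z$, and interpolate the positive factors in the neck.

*This connected sum is an equivalence of the first pair, supported in a small ball about $p$.* To see this, it suffices to extend the chart at $q$ to a trivialization of each member of the trivial pair. Two such charts differ by a germ $(\lambda z,h)$ with $\lambda>0$ and $\partial_xh>0$. Linear interpolation joins this germ to the identity through germs preserving $\arg z$. Cutting off the generating vector field gives the required extension.

### Joining

Let $C$ be a closed ball, or a closed disc in a cooriented surface $F$. A *base point* of $C$ is a point of $\partial C$ at which the pair is diagonal and its zero set crosses $\partial C$, respectively $F$, transversally.

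Call two such sets $C,C'$ *opposite* if there is a germ of diffeomorphism $\rho$ from $C$ to $C'$ that preserves base points and satisfies $\mathbf g\circ\rho=\mathbf g^*$. For balls, $\rho$ must reverse orientation. For discs, it must preserve the orientation, the surface and its coorientation.

**Lemma 4.1.** *Let $C,C'$ be disjoint and opposite. Join their base points by an arc $\gamma$, otherwise disjoint from them, on which the pair is diagonal. In the disc case, suppose $\gamma\subset F$. After a common equivalence supported near $\gamma$ and off $C\cup C'$, the union of $C$, $C'$ and a thin band along $\gamma$ is a ball satisfying (2), or a disc $\{|\zeta|\le1,\,x=0\}$ satisfying (1). Its involution extends $\rho$.*

*Proof.* Adjust $\gamma$ so that its ends correspond under $\rho$. Near its midpoint take coordinates $(\xi,\eta,x)$ in which $\gamma$ contains the segment $I=[-1,1]\times0\times0$, and $F=\{x=0\}$ in the disc case. There put $\rho=(-\xi,-\eta,-x)$ for balls and $\rho=(-\xi,-\eta,x)$ for discs. Using tubular neighbourhoods, extend $\rho$ to an involution near $C\cup\gamma\cup C'$.

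A thin invariant thickening of this set is the boundary sum of a linear ball or disc with two pieces exchanged by $\rho$. So $\rho$ is linear on it in suitable coordinates. It remains to make the common value $g$ of the pair odd under $\rho$ near $\gamma$.

The map $g'=\xi(1-\xi^2)+i\eta$ is odd. The segment $I$ is small for it, because
$$\big(e^{\xi x}g',\ \xi-x(1-3\xi^2)\big)$$
is injective on $I$ and has Jacobian $-(1-3\xi^2)^2-\xi^2(1-\xi^2)\neq0$ there. A thin neighbourhood of $\gamma$, minus $C\cup C'$, is connected and contains zeros near the base points. So Lemma 2.1 lets us arrange $g=g'$ near $I$.

The map $g$ is still odd near the base points. Apply Lemma 2.1 symmetrically there, off $C\cup C'$, to put a zero on $\gamma$ close to each end. Finally, apply Lemma 2.4 to the pair $(g,-g\circ\rho)$ on the first half of $\gamma$, between that zero and the nearer endpoint of $I$. Changing the second member means changing $g$ near the second half. ∎

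### Patches and flux

A *patch* is a cooriented disc $D$ with a base point, together with the germ of a pair along $D$. We require that $D$ be small and that the pair be diagonal on $\partial D$. Patches are taken up to orientation-preserving isomorphism of all these data. Let $D^*$ be the same disc with the pair $\mathbf g^*$.

Let $\mathcal D$ be the abelian group generated by patches, with the relations:

* $[D^*]=-[D]$;
* $\sum[D_i]=0$ whenever the $D_i$ are disjoint patches on a cooriented 2-sphere in a trivial pair, and the pair is diagonal on the rest of the sphere.

Replacing $\mathbf g$ by $(sg_1,sg_0)$ defines an involution $\tau$ of $\mathcal D$.

Let $F$ be a small cooriented square, with the pair diagonal on $\partial F$. A *patching* of $F$ is a nonempty finite family of disjoint patches $D_i$ in its interior, such that the pair is diagonal on the rest of $F$. The *flux* through $F$ is $\sum[D_i]\in\mathcal D$.

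**Lemma 4.2.** *Suppose $F$ has a patching.*

1. *The flux is independent of the patching and changes sign with the coorientation. It vanishes if the pair is diagonal on $F$.*
2. *If the flux vanishes, an equivalence supported in any given neighbourhood of $\operatorname{int}F$ makes the pair diagonal on $F$ outside finitely many disjoint discs satisfying (1), and on their boundaries. We can keep a transverse zero on $F$ outside these discs.*

*Proof.* (1) A ball around $F$ extends to a trivial pair. A patching of $F$ induces patchings of two close parallel copies $F^+$ and $F^-$. Any two of these three squares, joined along their diagonal rims, form a sphere.

The relation given by $F$ and $F^+$ shows that the downward flux through $F$ is independent of the patching. The relation given by $F$ and $F^-$ does the same for the upward flux. Adding these relations and subtracting the one for $F^+$ and $F^-$ shows that the two fluxes are opposite. If the pair is diagonal on $F$, it is diagonal on a whole sphere containing the patches, so the flux vanishes.

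(2) Zeros occur just off the surface near every base point. By Lemma 2.1 we can therefore create transverse diagonal zeros of either sign outside the patches. This applies both to $F$ and to the spheres in the relations.

Sum $F$ with such a sphere at two of these zeros, using charts in which the surfaces are $\{x=0\}$ and choosing signs so that the coorientations match. Since spheres in $S^3$ are standard, this is an equivalence that adds the patches of the sphere to those of $F$.

The sphere relations are closed under $*$. So, because the flux vanishes, after finitely many such sums the formal sum of the patches is an integer combination of expressions $D+D^*$. The patches then split into opposite couples. Join each couple by an arc in $F$, disjointly from everything else, and apply Lemma 4.1. A spare transverse zero can be created beforehand. ∎

### Beads

From now on, every ball of a configuration has a base point off the tubes. A *bead* is such a ball, together with the germ of the pair, the base point, the end discs and the germs of tube coordinates along them. Beads are taken up to orientation-preserving isomorphism, allowing $x\mapsto\pm x+\text{const}$.

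Let $c^*$ be the bead $c$ with the opposite orientation and the pair $\mathbf g^*$. Let $c^\tau$ be $c$ with the pair $(sg_1,sg_0)$. Let $\mathcal B$ be the abelian group generated by beads, with the relations:

* $[c^\tau]=[c]$ and $[c^*]=-[c]$;
* the beads of any configuration for a trivial pair sum to zero.

In a configuration for $G$, the bead $ac$ is isomorphic to $c^\tau$. The *class* of the configuration is the sum in $\mathcal B$ of one bead from each antipodal couple.

**Proposition 4.3.** *If $G$ has a nonempty configuration of class zero, then $G$ is equivalent to a piecewise symmetric map.*

*Proof.* Take the connected sum with a trivial pair carrying a configuration, at diagonal zeros outside both configurations. Such zeros exist near the base points. This is an equivalence of $G$ that adds the new beads and their antipodes.

Configurations for trivial pairs are closed under $*$. So after finitely many sums, the formal sum of beads modulo $\tau$ is an integer combination of expressions $c+c^*$. Hence the antipodal couples can be matched two by two, with matched couples having opposite representatives.

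The complement of the configuration is connected. Join matched representatives by arcs in it, disjoint from each other and from all their antipodes, and apply Lemma 4.1. The condition on end discs holds because isomorphisms of beads respect tube coordinates. ∎

## 5. Configurations from a grid

Identify $S^3$ radially with $\partial[-1,1]^4$. Divide it into cubes of side $1/N$, where $N$ is a multiple of $1000$. We measure distance in grid steps, using the maximum norm. For a vertex $v$ and an integer $0<k<N$, let $V(v,k)$ be the set of points within $k$ steps of $v$. It is a subcomplex and a PL ball, and it is disjoint from its antipode.

For a cell $\sigma$, let $\operatorname{St}\sigma$ be the open star of its barycentre in the barycentric subdivision. It contains the interior of $\sigma$, has diameter at most $2$, and meets only those closed cells that contain $\sigma$. Stars of distinct cells of the same dimension are disjoint.

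Call $G$ *admissible* if, for every vertex $v$, the set $\operatorname{St}v$ contains a zero and $V(v,100)$ is small. This is an open condition.

For admissible $G$, we construct a configuration for an equivalent map in five stages. At each stage we work on one cell of each antipodal couple. The diffeomorphisms used move points by at most $8$ steps in total, so every $V(v,90)$ stays small.

**Stage 1: vertices.** By Lemma 2.1 in $\operatorname{St}v$, make both members equal to one map near a round ball centred at $v$. Choose that map to have a zero in the interior of each incident edge. On each incident face, let it have a transverse zero on the segment from $v$ to the barycentre of the face. Composing $z$ with a suitable embedding of the ball gives such a map.

**Stage 2: edges.** By Lemma 2.4 in $\operatorname{St}e$, make the pair diagonal on each edge $e$.

The stars of the edges miss the segments used in Stage 1. So every face has a transverse zero joined to its boundary by a diagonal path, and therefore has a patching. The fluxes form a cellular 2-cochain $\Omega$ with values in $\mathcal D$. It is a cocycle, because the rounded boundary of each cube is a sphere in a trivial pair. It is also *equivariant*, meaning that $\Omega(aF)=\Omega(F)^\tau$.

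To continue, we need a *primitive*: an equivariant 1-cochain $\alpha$ with $d\alpha=-\Omega$. Suppose one is given.

**Stage 3: removing the flux.** We work in a round diagonal ball in $\operatorname{St}e$, centred at a zero on $e$. Patchings can be chosen to avoid this ball. Fix a face $F$ containing $e$, oriented so that $e$ occurs positively in $\partial F$. By Lemma 2.1, arrange that near the centre both members equal $z$, in coordinates with $e=\{z=0\}$ and $F=\{z\in\mathbb R_{\ge0}\}$.

Write $\alpha(e)$ as a sum of patches. Place each such patch $D$ in a trivial pair, and enlarge it by a diagonal collar to a disc $D^+$. By Lemma 2.1, applied off $D$, arrange the same cooriented local model at a point of $\partial D^+$. Now take the connected sum at this point and a point of $e$. Since $D^+$ is a standard disc in $S^3$, this is an equivalence that inserts $D$ into $F$ and keeps the pair diagonal on $e$.

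The flux through $F$ thus changes by $\alpha(e)$. The fluxes still form a cocycle, and only faces containing $e$ are affected. Going around $e$ cube by cube, we see that the change is the coboundary of the cochain with value $\alpha(e)$ on $e$ and zero elsewhere. After all edges are treated, the flux is $\Omega+d\alpha=0$.

**Stage 4: faces.** Apply Lemma 4.2(2) in $\operatorname{St}F$. Thicken the resulting discs to short tubes whose lateral boundaries are diagonal.

**Stage 5: cubes.** In each cube take a close push-off of the boundary, rounded, and dented along the tubes. It bounds a bead. A spare transverse zero on a face provides a base point. The pair is diagonal on the 2-skeleton outside the tubes, so sufficiently close push-offs give a configuration.

Let $\mathcal S(G)\subset\mathcal B$ be the set of classes of all configurations obtained in this way. It is empty if no primitive exists.

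The choices at a cell $\sigma$ need only local input. This is the current pair on $\operatorname{St}\sigma$, together with $\alpha(\sigma)$ in Stage 3 and the adjacent tubes in Stage 5. A *rule* specifies a choice for every cell, stage and possible input. Every run of the construction follows some rule.

Once a rule is fixed, $G$ determines $\Omega$, and $(G,\alpha)$ determines the configuration and its class $o(G,\alpha)$. *Each flux and each bead depends only on the attached pair, the rule and $\alpha$ within 10 steps of it.*

**Lemma 5.1.** *Suppose two triples (admissible map, rule, primitive) agree outside $W=V(v,30)\cup aV(v,30)$. Suppose the two maps are related by an equivalence supported in $\operatorname{int}W$. Then the two classes are equal.*

*Proof.* Put $V=V(v,60)$. By locality, the two resulting pairs and configurations agree near $\partial V$ and outside $V\cup aV$. On $V$, the pairs are related by an equivalence supported in $\operatorname{int}V$.

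Since $V(v,90)$ is small, the first resulting pair extends from $V(v,70)$ to a trivial pair on $S^3$. Keep the beads in $V$ and the tubes on the faces of $V$. Make the complementary ball into a single bead $c$, as in Stage 5. This is a configuration for a trivial pair. Hence the beads in $V$ sum to $-[c]$.

Now substitute the second pair and its configuration inside $V$. The pair remains trivial and $c$ is unchanged. So the new beads in $V$ also sum to $-[c]$. ∎

For a cochain $\beta$, define $\bar\beta$ by $\bar\beta(a\sigma)=\beta(\sigma)^\tau$. Fix a coordinate reflection $\kappa$ of $S^3$, and put $G^\dagger=-s\,G\circ\kappa$.

**Proposition 5.2.** *Let $G$ be admissible.*

1. *For any fixed rule, $\mathcal S(G)$ is the set of values $o(G,\alpha)$. Adding the coboundary of an equivariant 0-cochain to $\alpha$ does not change $o(G,\alpha)$.*
2. *$\mathcal S$ is constant along paths of admissible maps.*
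3. *If $G\circ a=sG$, then $0\in\mathcal S(G)$.*
4. *$\mathcal S(G^\dagger)=-\mathcal S(G)$.*

*Proof.* Change the rule at one antipodal couple of cells at $v$, or change $G$ by an equivalence supported in the interior of $V(v,2)\cup aV(v,2)$ that preserves admissibility. Then $\Omega$ changes by $\eta+\bar\eta$, where $\eta$ is a relative cocycle of $(V,\partial V)$ for $V=V(v,20)$.

Since $H^2(V,\partial V;\mathcal D)=0$, we have $\eta=d\beta$ for a relative cochain $\beta$. The map $\alpha\mapsto\alpha-\beta-\bar\beta$ is a bijection between old and new primitives. By Lemma 5.1 it preserves the class.

Changing the rule one cell at a time proves the first assertion of (1). The second follows from Lemma 5.1, one vertex at a time.

For (2), let $G'$ be close to $G$. Use a partition of unity subordinate to the sets $\operatorname{int}V(v,2)$ to add $G'-G$ to $G$ one piece at a time. All intermediate maps are admissible. By stability, each step is an equivalence of the kind just treated. So $\mathcal S$ is locally constant.

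In (3) the pair is diagonal. Use common equivalences in Stage 1, take $\alpha=0$, and do nothing in Stages 2–4. Each bead is then diagonal and small. It forms by itself a configuration for a diagonal trivial pair, so its class is zero.

For (4), the pair attached to $G^\dagger$ is $-s\,\mathbf g\circ\kappa$. Transporting a run for $G$ gives a run for $G^\dagger$, in which each bead $c$ is replaced by $(c^*)^\tau$. ∎

## 6. Proof of the Theorem

Let $G_K$ be a book map for the given open book.

**Step 1: a symmetric starting point.** Give positive plumbings index $1$ and negative plumbings index $-1$. Give their inverses the opposite indices. By (GG), a chain of these operations leads from the trivial book to $G_K$. Let $n$ be its total index.

We construct a map $L$ with $L\circ a=sL$ that is also reached from the trivial book by a chain of index $n$. If $n$ is even, start from the first coordinate $z_1$ on $S^3\subset\mathbb C^2$, with $s=-1$. If $n$ is odd, start from the positive Hopf book $z_1z_2$, which has index $1$, with $s=1$.

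The model $P$ embeds in the trivial book, so its compact balls are small. By Lemma 2.1 we can therefore plumb inside a small ball about a zero, and symmetrically in the antipodal ball. Since $a$ preserves orientation, this changes the index by $2$ or $-2$, as we choose. Repeating gives $L$.

Fix this $s$. There is now a chain of total index zero from $L$ to $G_K$.

**Step 2: standard position.** Put $v_0=(1,0,0,0)$ and $V_j=V(v_0,jN/10)$ for $j=1,\dots,4$. These subsets of $S^3$ do not depend on $N$.

Fix an oriented chart near $V_4$ in which $P=P'$ outside a compact subset of $\operatorname{int}V_1$, and in which both maps have zeros in $\operatorname{int}V_1$. Fix also a book map $P_0$ near $aV_4$, for which $aV_4$ is small and has a zero in its interior.

Call $(G,G')$ a *standard plumbing* if:

* $G=P$ and $G'=P'$ near $V_4$;
* $G=G'$ outside $V_1$;
* $G=P_0$ near $aV_4$.

By the disc theorem and Lemma 2.1, every positive plumbing is equivalent to a standard one. Each of the four *zones*
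$$\operatorname{int}V_1,\qquad\operatorname{int}V_4\setminus V_1,\qquad\operatorname{int}aV_4,\qquad S^3\setminus(V_4\cup aV_4)$$
is connected and contains zeros of both maps.

Represent the steps of our chain by $(A_i,B_i)$, $1\le i\le r$. Each is a standard plumbing, the image of one under $\dagger$, or the reverse of one of these. Put $B_0=L$ and $A_{r+1}=G_K$. For each $i$, choose an isotopy $\varphi_{i,t}$, $0\le t\le1$, starting at the identity, such that $A_{i+1}$ is a positive multiple of $B_i\circ\varphi_{i,1}$.

**Step 3: making the chain admissible.** For each $i$, cover $S^3$ by the interiors of finitely many round charts for $B_i$. Choose $N$ so large that every set $\varphi_{i,t}(V(v,100))$ lies in one of them.

A system of disjoint fingers for a map $G$ gives a diffeomorphism $\psi$ carrying each tip to the zero set. It is isotopic to the identity within an arbitrarily thin neighbourhood of the fingers. The map $\widetilde G=G\circ\psi$ vanishes at the tips.

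For every $A_i$ and $B_i$, choose such a system with a tip in each $\operatorname{St}v$, subject to the following conditions.

* For $L$, the system and its diffeomorphism are $a$-invariant.
* For a standard plumbing, each finger lies in one zone, and the choices for $G$ and $G'$ agree outside $V_1$.
* Inside $V_4\cup aV_4$, the choices are the same for all standard plumbings.
* For images under $\dagger$, we use the reflected choices.

We claim that $\widetilde B_i$ and $\widetilde A_{i+1}$ can be joined by a path of admissible maps.

For $B_i$ we have two finger systems: its own, and the image under $\varphi_{i,1}$ of that of $A_{i+1}$. Choose a third system, disjoint from both, whose tips are so dense that every $\varphi_{i,t}(\operatorname{St}v)$ contains one. Call the three diffeomorphisms $\psi_0,\psi_1,\psi$.

Take all fingers generic for the finitely many charts concerned, and only then choose their neighbourhoods. By Lemma 2.3, we can take these so thin that the union of any chart with the neighbourhoods for $\psi$ and $\psi_0$, or for $\psi$ and $\psi_1$, is small for $B_i$.

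The isotopies now give a path
$$B_i\psi_0\ \to\ B_i\psi_0\psi\ \to\ B_i\psi\ \to\ B_i\psi\varphi_{i,1}\ \to\ B_i\psi_1\psi\varphi_{i,1}\ \to\ B_i\psi_1\varphi_{i,1}.$$
At every moment, one complete finger system supplies a zero in each $\operatorname{St}v$. Also, the diffeomorphism in use carries each $V(v,100)$ into one of the small unions just described. So the path is admissible. Its last term is a positive multiple of $\widetilde A_{i+1}$, which proves the claim. By Proposition 5.2(2),
$$\mathcal S(\widetilde B_i)=\mathcal S(\widetilde A_{i+1}).\tag{4}$$

**Step 4: plumbing adds a constant.** We claim that there is an element $h\in\mathcal B$ such that
$$\mathcal S(\widetilde G')=\mathcal S(\widetilde G)+h\tag{5}$$
for all the standard plumbings in use.

Fix a rule. On $V_4$, the pair attached to $\widetilde G$ is the same for all these plumbings, and so is the pair attached to $\widetilde G'$. By locality,
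$$\Omega'-\Omega=d(\beta+\bar\beta)$$
for one fixed relative cochain $\beta$ of $(V_2,\partial V_2)$. So $\alpha\mapsto\alpha-\beta-\bar\beta$ is a bijection between primitives. Consider
$$\Delta=o(\widetilde G',\alpha-\beta-\bar\beta)-o(\widetilde G,\alpha).$$

By locality again, $\Delta$ depends only on the restriction of $\alpha$ to $V_3$, and not otherwise on the plumbing. By Proposition 5.2(1), it is unchanged when we add the coboundary of an equivariant 0-cochain to $\alpha$.

Now take two primitives, possibly belonging to different standard plumbings. They have the same coboundary on $V_3$. Since $H^1(V_3;\mathcal D)=0$, they differ there by $d\phi$ for a 0-cochain $\phi$. Extend $\phi$ by zero. Adding $d(\phi+\bar\phi)$ to one primitive makes the two agree on $V_3$. Hence $\Delta$ is a constant $h$, which proves (5).

**Step 5: conclusion.** By (5) and Proposition 5.2(4), a step of index $\pm1$ translates $\mathcal S$ by $\pm h$. The total index is zero, so (4) gives
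$$\mathcal S(\widetilde G_K)=\mathcal S(\widetilde L).$$
The right side contains $0$ by Proposition 5.2(3). By Proposition 4.3, $G_K$ is therefore equivalent to a piecewise symmetric map. Proposition 3.1 completes the proof. ∎

The Corollary follows from the Theorem and Milnor's fibration theorem.
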